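# Almost Every Observable of a Hyperbolic Map Is Optimized by a Periodic Orbit

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper shows that, for a uniformly hyperbolic or expanding map, almost every function attains its largest time average on a periodic orbit. "Almost every" is meant in the sense of prevalence. The result covers Hölder functions on shifts of finite type, and $C^\alpha$ functions with $0<\alpha<2$ for expanding maps and Axiom A diffeomorphisms in any dimension. It confirms the probabilistic conjecture of Hunt and Ott in these classes. The proof treats the problem as a linear program and perturbs its objective at random. The value function then becomes differentiable at an explicit rate, and this rate is incompatible with an aperiodic optimum. The case $\alpha\ge2$ is not covered.

## 1 Introduction

Ergodic optimization asks which invariant measure of a dynamical system gives a function its largest average. A chaotic system has a very large set of invariant measures, and every ergodic one is optimal for some continuous function. Nevertheless, Hunt and Ott (1996) conjectured that in a typical parameterized family of regular functions, the optimum is a periodic orbit for Lebesgue almost every parameter. The analogous statement for Baire category is now a theorem for Hölder and $C^1$ functions. The probabilistic statement has been obtained only in special settings, which do not include Hölder functions on the full two-symbol shift.

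This paper proves the probabilistic statement for uniformly hyperbolic and expanding maps. We construct a Gaussian random function $\xi$, of arbitrarily small size, with the following property. For every Lipschitz $f$, with probability 1, the function $f+\xi$ has a unique maximizing measure. That measure is a periodic orbit, and it remains optimal under small changes of the function. On a manifold, $\xi$ can be taken of class $C^\alpha$ for any $\alpha<2$.

The approach comes from work of Cho and Russell (2018) on inference in partially identified models. They replace regularity conditions on a linear program, which are hard to check, by a random perturbation under which the conditions hold almost surely. The perturbed program has a unique solution and a differentiable value function. Ergodic optimization is also a linear program, so the same plan is available. Uniqueness is not enough here, because the feasible set has many extreme points that are not periodic. We therefore need differentiability with a rate, at every spatial scale.

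The argument has two parts. We first state a growth condition on the program and prove that it forces a periodic optimum. This deterministic implication is the main new step. We then show that the random perturbation produces the condition almost surely.

### 1.1 Related Literature

Surveys are given by Bochi (2018) and Jenkinson (2019). Yuan and Hunt (1999) formulated the category version of the conjecture. Partial results are due to Contreras, Lopes and Thieullen (2001), Bressaud and Quas (2007) and Morris (2008), among others. Contreras (2016) proved it for Lipschitz functions and expanding maps. Huang, Lian, Ma, Xu and Zhang (2019) extended it to hyperbolic maps and $C^1$ functions. These results give open dense sets, which can still be small in the sense of measure.

On the probabilistic side, Bousch (2000) treated a trigonometric family over the doubling map, and Morris (2021) showed that uniqueness of the maximizing measure is prevalent. The closest papers are the following three. Bochi and Zhang (2016) and Ding, Li and Zhang (2024) prove prevalence of periodic optimization on the full shift, using random coefficients at each scale. Both require variations that decay faster than any exponential, which excludes the Hölder classes. Gao, Shen and Zhang (2025) prove typicality in both senses for real analytic expanding maps of the circle, in every smoothness class, by one-dimensional methods.

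Our result needs neither super-exponential regularity nor dimension one. For $1<\alpha<2$, we are not aware of an earlier proof of even the density of periodic optimization for general hyperbolic maps. This account may miss very recent preprints.

Several tools are borrowed. The genericity used by Cho and Russell goes back to Spingarn and Rockafellar (1979). Our Lemma 2 is a Gaussian form of the isolation lemma of Mulmuley, Vazirani and Vazirani (1987); similar stability estimates appear in Block, Dagan, Golowich and Rakhlin (2022). Lemmas A.1 and A.2 are known (see Bousch, 2011, and Su and Thieullen) and are reproved for completeness. Cutting an orbit at a close return is used by Contreras and by Huang et al. Using entropy to find short orbits is an idea of Bressaud and Quas. The observation that distinct strings with the same subwords must contain repeats appears in Ukkonen (1992). Lemma 3 adapts the locking argument of Yuan and Hunt.

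Section 2 gives an overview, Section 3 states the assumptions and results, Section 4 discusses the perturbation, and Section 5 concludes. All proofs are in Appendix A.

**Notation.** For a compact metric space $(X,d)$, the space $\mathrm{Lip}(X)$ has norm $\|h\|=\sup|h|+\mathrm{Lip}(h)$. The set of $T$-invariant Borel probability measures is $\mathcal M$. The uniform measure on a periodic orbit $O$ is $\nu_O$. The letters $c,C$ denote positive constants that may change between lines.

## 2 Overview

For a continuous map $T:X\to X$ and a continuous function $h$, consider the linear program
$$
\beta(h):=\max_{\nu\in\mathcal M}\int h\,d\nu .
$$
Its solutions are the *maximizing measures*. The *deficit* of $\nu\in\mathcal M$ is $\mathrm{def}(\nu):=\beta(h)-\int h\,d\nu$. We have three examples in mind.

**Example 1 (Shifts of Finite Type).** Let $X$ be a one-sided or two-sided shift of finite type. Let $d(x,y)=\theta^{j}$, where $\theta\in(0,1)$ and $j$ is the smallest $|i|$ with $x_i\ne y_i$. The function space is $\mathrm{Lip}(X)$. As $\theta$ varies, this gives all the Hölder classes.

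**Example 2 (Expanding Maps).** Let $T$ be a $C^1$ uniformly expanding map of a closed Riemannian manifold $X=M$. The function space is $\mathrm{Lip}(M)$, or $C^\alpha(M)$ with $0<\alpha<2$. For $1<\alpha<2$ this means that the derivative is $(\alpha-1)$-Hölder.

**Example 3 (Hyperbolic Sets).** Let $X$ be a locally maximal hyperbolic set of a $C^1$ diffeomorphism of $M$, with the same function spaces. This includes Anosov diffeomorphisms. It also includes Axiom A diffeomorphisms, whose invariant measures live on such a set.

For a periodic orbit $O$ of period $q$, call $D(O):=q\,\mathrm{def}(\nu_O)$ its *total deficit*. Define the nondecreasing function
$$
g(t):=\text{the smallest period of a periodic orbit with } D(O)\le 2^{-t}. \tag{1}
$$
A periodic maximizing measure exists exactly when $g$ is bounded. The argument runs as follows.

**Step 1.** Perturb the objective at each scale $2^{-n}$ by independent Gaussian bumps of height about $2^{-rn}$, where $1\le r<2$.

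**Step 2.** Show that, almost surely, measures with small deficit distribute their mass in nearly the same way at each scale.

**Step 3.** If the optimum is aperiodic, use its entropy to build two approximate orbits that have the same endpoints but differ in between. By Step 2 they visit the same places, so they must do so in a different order. Splicing them gives a short orbit. This shows that $g(t)\le Ct\log^2t$ for arbitrarily large $t$.

**Step 4.** Since $r<2$, such slow growth gives long ranges of $t$ on which $g$ fails to double. On such a range, the shortest orbit is well separated, and by Step 2 the optimum concentrates near it. This produces an orbit of almost the same period and far smaller deficit. Iterating shows that $g$ is bounded.

## 3 Methodology

### 3.1 Main Assumptions

A *periodic pseudo-orbit* of length $q$ is a sequence $(x_i)_{i\in\mathbb Z/q}$ in $X$. Its *jumps* are the numbers $d(Tx_i,x_{i+1})$.

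**Assumption 1.** $X$ is a compact metric space and $T$ is $K$-Lipschitz, $K\ge1$. Moreover:

(i) There are $\delta_0>0$, $\lambda\in(0,1)$ and $C_0\ge 1$ such that, if $d(T^ix,T^iy)\le\delta_0$ for $0\le i\le m$, then for these $i$,
$$
d(T^ix,T^iy)\le C_0\lambda^{\min(i,m-i)}\big(d(x,y)+d(T^mx,T^my)\big).
$$

(ii) For every $\varepsilon>0$ there is $\delta>0$ with the following property. Every periodic pseudo-orbit $(x_i)_{i\in\mathbb Z/q}$ with jumps at most $\delta$ admits $(y_i)_{i\in\mathbb Z/q}$ with $Ty_i=y_{i+1}$ and $d(x_i,y_i)\le\varepsilon$.

No transitivity is required. The next assumption describes the function space.

**Assumption 2.** $\mathcal B$ is a Banach space of functions whose restriction to $X$ is a bounded map into $\mathrm{Lip}(X)$. There are $r\in[1,2)$, an integer $\kappa$, and finite families $(\varphi_{n,z})_{z\in Z_n}\subset\mathcal B$ for $n\ge1$, such that:

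(i) On $X$, the $\varphi_{n,z}$ are nonnegative and sum to 1. At most $\kappa$ of them are nonzero at any point, and each set $\{\varphi_{n,z}>0\}$ has diameter at most $2^{-n}$.

(ii) $|Z_n|\le2^{\kappa n}$, and $\|\sum_za_z\varphi_{n,z}\|_{\mathcal B}\le\kappa\,2^{rn}\max_z|a_z|$ for all real $a_z$.

**Lemma 1.** *Examples 1–3 satisfy Assumptions 1 and 2. For $C^\alpha(M)$ with $\alpha<1$, the metric is taken to be $d^\alpha$.*

### 3.2 A Quantitative Form of Differentiability

We compare measures at scale $2^{-n}$ through
$$
\|\nu-\nu'\|_n:=\Big(\sum_{z\in Z_n}\Big(\int\varphi_{n,z}\,d(\nu-\nu')\Big)^2\Big)^{1/2},
$$
and we set $\tau(n,k):=2^{-rn}n^{-5}4^{-k}k^{-2}$.

**Definition 1 (Condition (QG)).** A function $h\in\mathrm{Lip}(X)$ satisfies condition (QG), for "quadratic growth", if there is $n_0$ such that for all $n\ge n_0$, $k\ge1$ and $\nu,\nu'\in\mathcal M$,
$$
\max\{\mathrm{def}(\nu),\mathrm{def}(\nu')\}\le\tau(n,k)\quad\Longrightarrow\quad\|\nu-\nu'\|_n<2^{-k}.
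$$

Up to logarithms, the deficit must grow like the squared distance from the optimum. In dual terms, $\beta$ is differentiable at $h$ in each direction $\varphi_{n,z}$, with an explicit error (see Lemma A.4).

**Theorem 1.** *Suppose Assumptions 1 and 2 hold. If $h\in\mathrm{Lip}(X)$ satisfies condition (QG), then some periodic orbit is maximizing for $h$.*

Condition (QG) involves infinitely many scales and cannot be checked directly. The next subsection obtains it by randomization.

### 3.3 The Perturbation Approach

Fix any $\bar\varepsilon>0$. Let $\xi_{n,z}$ be independent standard normal variables, and define
$$
\xi:=\bar\varepsilon\sum_{n\ge1}2^{-rn}n^{-2}\sum_{z\in Z_n}\xi_{n,z}\,\varphi_{n,z}. \tag{2}
$$
Since $\mathbb E\max_z|\xi_{n,z}|\le C\sqrt n$, the series converges absolutely in $\mathcal B$ almost surely, and $\mathbb E\|\xi\|_{\mathcal B}\le C\bar\varepsilon$.

**Lemma 2.** *Suppose Assumption 2 holds. For every $f\in\mathrm{Lip}(X)$, the function $f+\xi$ satisfies condition (QG) almost surely.*

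The important feature is that the number of bumps enters the proof only through its logarithm. The estimate therefore remains useful for orbits of very long period.

### 3.4 From Differentiability to Prevalence

Say that $h$ is *locked at $O$* if $\nu_O$ is the unique maximizing measure for every function in a $\mathrm{Lip}(X)$-neighborhood of $h$. The locked functions form an open subset of $\mathcal B$.

**Lemma 3.** *Suppose Assumptions 1 and 2 hold. For every $f\in\mathrm{Lip}(X)$ and every periodic orbit $O$, the event that $O$ is maximizing for $f+\xi$ but $f+\xi$ is not locked at $O$ has probability zero.*

The following is the main result.

**Theorem 2.** *Suppose Assumptions 1 and 2 hold. For every $f\in\mathrm{Lip}(X)$ and every $\bar\varepsilon>0$, the function $f+\xi$ is almost surely locked at a periodic orbit.*

A Borel set is *prevalent* if some compactly supported probability measure gives full measure to all its translates (Hunt, Sauer and Yorke, 1992).

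**Corollary 1.** *In each of Examples 1–3:*

*(a) The functions locked at a periodic orbit form an open, dense and prevalent subset of $\mathcal B$.*

*(b) Let $p\mapsto f_p\in\mathcal B$ be any continuous family indexed by an open subset of a Euclidean space. For almost every $\xi$, the parameters $p$ for which $f_p+\xi$ is locked at a periodic orbit form an open set of full Lebesgue measure.*

Part (b) is the statement about typical families conjectured by Hunt and Ott, for these function classes.

## 4 Discussion of the Perturbation

The size $\bar\varepsilon$ plays no role in the conclusion, but the randomness does. Suppose $Y$ is a closed invariant set without periodic points and $\xi$ is a fixed function. For $f=-d(\cdot,Y)-\xi$, the sum $f+\xi$ has no periodic maximizing measure. Thus no deterministic perturbation can replace (2).

The restriction $r<2$ enters in Step 4. Nearly linear growth of $g$ guarantees ranges $[t,r_1t]$ on which $g$ does not double only when $r_1<2$. Bumps of height $2^{-rn}$ require $r_1>r$. We do not know whether Corollary 1 holds for $\alpha\ge2$ in this generality.

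## 5 Conclusion

This paper shows that periodic optimization is prevalent for hyperbolic and expanding maps in every smoothness class below $C^2$. A random perturbation makes the value of the underlying linear program differentiable at a controlled rate, and that rate forces a periodic solution. Two questions remain. One is the extension to smoother functions. The other is the distribution of the optimal period, which the experiments of Hunt and Ott suggest has a rapidly decaying tail.

## Appendix A: Proofs

### A.1 Preliminaries

There are finitely many periodic orbits of each period. Indeed, by Assumption 1(i) with $m\to\infty$, two fixed points of $T^q$ that stay $\delta_0$-close for $q$ steps coincide. Hence these points are uniformly separated.

**Lemma A.1.** *There are $\delta_1,C_1>0$ such that every periodic pseudo-orbit with jumps $\varepsilon_i\le\delta_1$ admits $(y_i)_{i\in\mathbb Z/q}$ with $Ty_i=y_{i+1}$ and $\sum_id(x_i,y_i)\le C_1\sum_i\varepsilon_i$.*

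*Proof.* Fix $m$ with $C_0\lambda^m\le1/4$, and put $E_i=K^{2m}\sum_{j=i-m}^{i+m-1}\varepsilon_j$. Then $d(T^jx_{i-m},x_{i-m+j})\le E_i$ for $0\le j\le2m$. Take $\delta_1$ so small that $E_i\le\delta_0/2$ and Assumption 1(ii) supplies an orbit with $e_i:=d(x_i,y_i)\le\delta_0/2$. Applying Assumption 1(i) to $x_{i-m}$ and $y_{i-m}$ gives
$$
e_i\le E_i+\tfrac14\,(e_{i-m}+e_{i+m}+E_i).
$$
Summing over $i$ proves the claim. ∎

For any probability measure $\nu$, let $\Delta(\nu):=\sup\{|\int(u\circ T-u)\,d\nu|:\mathrm{Lip}(u)\le1\}$.

**Lemma A.2.** *Every $h\in\mathrm{Lip}(X)$ admits $u$ with $\mathrm{Lip}(u)\le C\|h\|$ and $\beta(h)-h+u-u\circ T\ge0$, where $C$ does not depend on $h$. Consequently, for every probability measure $\nu$,*
$$
\int h\,d\nu\le\beta(h)+C\|h\|\,\Delta(\nu). \tag{A.1}
$$

*Proof.* Define the $A$-cost of a chain $x_0,\dots,x_m$ as
$$
\sum_{i<m}\big[\beta(h)-h(x_i)+A\,d(Tx_i,x_{i+1})\big].
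$$
Put $A_0=C_1\|h\|$. By Lemma A.1, a closed chain with jumps at most $\delta_1$ has nonnegative $A_0$-cost.

Partition $X$ into $J$ cells of diameter at most $\delta_1/2$, and consider a chain with jumps at most $\delta_1/2$. Let $x_j$ be its last point in the cell of $x_0$. Closing the chain there shows that the terms with $i<j$ sum to at least $-A_0\delta_1/2$. The term $i=j$, if present, is at least $-2\|h\|$. Restart from $x_{j+1}$. There are at most $J$ rounds, so the $A_0$-cost is at least $-B$, where $B:=J(A_0\delta_1/2+2\|h\|)$.

Now let $A=A_0+2(B+2\|h\|)/\delta_1$. Each term with a jump above $\delta_1/2$ is at least $B$. Splitting at these jumps shows that every chain has $A$-cost at least $-B$. Let $u(y)$ be the infimum of the $A$-cost over chains with $m\ge1$ ending at $y$. Then $u$ is finite and $A$-Lipschitz. Appending $Ty$ to a chain gives $u(Ty)\le u(y)+\beta(h)-h(y)$. ∎

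Call an integer $n$ *fine* for a periodic orbit $O$ if $2^{1-n}\le\delta_0$ and distinct points of $O$ are more than $(K+2)2^{-n}$ apart.

**Lemma A.3.** *Let $n$ be fine for an orbit $O$ of period $q$. Let $N=\{y:d(y,O)\le2^{-n}\}$, and let $\psi$ be the sum of those $\varphi_{n,z}$ that are nonzero somewhere on $O$. Then:*

*(a) $\psi$ has at most $\kappa q$ terms, $\psi=1$ on $O$, $0\le\psi\le\mathbf 1_N$, and $q\le2^{\kappa n}$.*

*(b) If $y,Ty,\dots,T^my\in N$ and $x$ is the point of $O$ nearest to $y$, then $d(T^iy,T^ix)=d(T^iy,O)\le2^{-n}$ for $0\le i\le m$.*

*Proof.* Part (a) follows from Assumption 2, because each $\varphi_{n,z}$ is nonzero at no more than one point of $O$. For (b), a point of $O$ within $2^{-n}$ of $Ty$ is within $(K+1)2^{-n}$ of $Tx$, so it equals $Tx$. Now use induction. ∎

### A.2 Proof of Theorem 1

Let $h$ satisfy (QG), and suppose that no periodic orbit is maximizing. Fix a maximizing measure $\mu$ with support $Y$. Constants may now depend on $h$ and $\mu$.

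Let $F=\beta(h)-h+u-u\circ T\ge0$ be given by Lemma A.2. Then $\mathrm{def}(\nu)=\int F\,d\nu$ for $\nu\in\mathcal M$, and $D(O)=\sum_{x\in O}F(x)$. Also $F=0$ on $Y$, and $TY\subset Y$. The measure $\mu$ has no atoms, since an atom would be periodic by Poincaré recurrence and would have a maximizing orbit.

By Lemma A.1, a periodic pseudo-orbit of length $q$ with jumps $\varepsilon_i\le\delta_1$ yields a periodic orbit $O$ of period at most $q$ with
$$
D(O)\le\sum_iF(x_i)+C_2\sum_i\varepsilon_i,\qquad C_2:=1+C_1\mathrm{Lip}(F). \tag{A.2}
$$

**Lemma A.4.** *For $n\ge n_0$, $k\ge1$, $z\in Z_n$ and every probability measure $\nu$ on $Y$, not necessarily invariant,*
$$
\int\varphi_{n,z}\,d(\nu-\mu)\le2^{-k}+C\,\Delta(\nu)/\tau(n,k).
$$

*Proof.* Write $\tau=\tau(n,k)$, $\varphi=\varphi_{n,z}$ and $w=-F+\tau\varphi$. Since $\tau\le2^{-rn}$, we have $\|w\|\le C$.

Let $\nu'\in\mathcal M$. If $\mathrm{def}(\nu')\le\tau$, then (QG) gives $\int w\,d\nu'\le\tau(\int\varphi\,d\mu+2^{-k})$. Otherwise $\int w\,d\nu'\le0$. Hence
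$$
\beta(w)\le\tau\Big(\int\varphi\,d\mu+2^{-k}\Big).
$$
Since $F=0$ on $Y$, we have $\int w\,d\nu=\tau\int\varphi\,d\nu$. Now apply (A.1) to $w$. ∎

**Lemma A.5.** *We have $g(t)\le Ct\log^2t$ for arbitrarily large $t$. In particular, $g$ is finite everywhere.*

*Proof.* **A partition.** For each $p\in X$, choose a radius $\rho_p\in(0,\delta_0/2)$ at which the monotone function $\rho\mapsto\mu\{d(\cdot,p)\le\rho\}$ is differentiable. Finitely many of the open balls $B(p,\rho_p)$ cover $X$. They generate a partition into $J$ cells of diameter at most $\delta_0$, and for all $\delta>0$,
$$
\mu\{x:\text{some point within distance }\delta\text{ of }x\text{ lies in another cell}\}\le C\delta. \tag{A.3}
$$

The *$\ell$-name* of $x$ is the sequence of cells containing $x,\dots,T^{\ell-1}x$. Let $H_\ell$ be its Shannon entropy under $\mu$. For even $\ell$, Assumption 1(i) shows that points $x,y$ with the same $\ell$-name satisfy
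$$
d(T^{\ell/2}x,T^{\ell/2}y)\le\varepsilon:=2C_0\delta_0\lambda^{\ell/2-1}. \tag{A.4}
$$
Since $\mu$ is invariant and has no atoms, the largest probability of an $\ell$-name tends to zero. Thus $H_\ell\to\infty$. The product $\prod_j(1+j^{-2})$ converges, so there are arbitrarily large $\ell=2^j$ with
$$
H_{2\ell}-H_\ell\ge H_\ell/j^2 .
$$
Fix a large such $\ell$, and put $m=2j^2$ and $b=m\ell$.

**Two random pseudo-orbits.** Let $U_0,\dots,U_m$ be the stationary Markov chain in which each pair $U_aU_{a+1}$ has the law of the $2\ell$-name under $\mu$. Given the chain, draw $p_a\in Y$ from $\mu$ conditioned on having the name $U_aU_{a+1}$, for $0\le a<m$. Each $p_a$ has unconditional law $\mu$. Define
$$
x_{a\ell+i}=T^{\ell/2+i}p_a\quad(0\le a<m,\ 0\le i<\ell),\qquad x_b=Tx_{b-1}.
$$
Every $x_i$ lies in $Y$ and has law $\mu$. By (A.4), $d(Tx_i,x_{i+1})\le\varepsilon$. The cells of $x_0,\dots,x_{b-1}$ determine $W:=(U_1,\dots,U_{m-1})$.

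Let $(W',(x_i'))$ be a second copy of this construction, with the same $(U_0,U_m)$ and conditionally independent given that pair. By (A.4),
$$
d(x_0,x_0')\le\varepsilon,\qquad d(x_b,x_b')\le\varepsilon .
$$
The chain has entropy $H_\ell+m(H_{2\ell}-H_\ell)\ge3H_\ell$, while $(U_0,U_m)$ has entropy at most $2H_\ell$. Conditional independence and Fano's inequality give
$$
H_\ell\le H(W\mid U_0,U_m)\le H(W\mid W')\le\log2+\Pr(W\ne W')\,b\log J .
$$
For large $\ell$ it follows that $\Pr(W\ne W')\ge1/(b\log J)$.

Let $k=(\kappa+1)n$, where $n=\lfloor c\ell\rfloor$. Choose the constant $c>0$ so small that $\varepsilon\le2^{-k}\tau(n,k)$ for all large $\ell$. This is possible because $2^{-k}\tau(n,k)\ge2^{-Cn}$. Note that $b\le Cn\log^2n$.

If $W\ne W'$, then $x_i$ and $x_i'$ lie in different cells for some $i<b$. By (A.3),
$$
\Pr\big(d(x_i,x_i')>2^{-n}\text{ for some }i<b\big)\ge\frac1{b\log J}-Cb2^{-n}. \tag{A.5}
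$$

**The two copies visit the same places.** For $z\in Z_n$, let $S_z=\sum_{i<b}\varphi_{n,z}(x_i)$, and define $S_z'$ in the same way. Fix $z$. Let $(y_i)$ be $(x_i)$ if $S_z\ge S_z'$, and $(x_i')$ otherwise. Let $\nu$ be the average of the laws of $y_0,\dots,y_{b-1}$. Then
$$
\int\varphi_{n,z}\,d(\nu-\mu)=\frac{\mathbb E|S_z-S_z'|}{2b}.
$$
For $\mathrm{Lip}(u)\le1$, the sum $\sum_{i<b}(u(Ty_i)-u(y_i))$ differs from $u(x_b)-u(x_0)$ by at most $(b+2)\varepsilon$. The latter has mean zero, so $\Delta(\nu)\le3\varepsilon$. Lemma A.4 now gives $\mathbb E|S_z-S_z'|\le Cb2^{-k}$. Summing over the at most $2^{\kappa n}$ indices $z$,
$$
\Pr\Big(\sum_z|S_z-S_z'|\ge1\Big)\le Cb2^{-n}. \tag{A.6}
$$

**Splicing.** Since $b^22^{-n}\to0$, (A.5) and (A.6) give a realization with two properties: $\sum_z|S_z-S_z'|<1$, and $d(x_{i_*},x_{i_*}')>2^{-n}$ for some $i_*<b$.

For each $i<b$ there is $\sigma(i)<b$ with $d(x_i,x_{\sigma(i)}')\le2^{-n}$. Otherwise, summing $S_z-S_z'$ over the $z$ with $\varphi_{n,z}(x_i)>0$ would give at least 1.

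Since $\sigma(i_*)\ne i_*$, the self-map $\sigma$ of $\{0,\dots,b-1\}$ is not strictly increasing. Choose $i<i'$ with $\sigma(i')\le\sigma(i)$, and form the periodic pseudo-orbit
$$
x_i,\dots,x_{i'-1},\ x'_{\sigma(i')},\dots,x'_{\sigma(i)-1}.
$$
The second part is empty if $\sigma(i)=\sigma(i')$. This pseudo-orbit lies in $Y$, has length at most $2b$, and has total jump at most $2b\varepsilon+2\cdot2^{-n}\le3\cdot2^{-n}$. By (A.2), $g(n-C)\le2b\le Cn\log^2n$. ∎

Fix numbers $r<r_1<r_2<2$.

**Lemma A.6.** *For all sufficiently large $t$ and all $s\ge r_1t$, if $g(s)<2g(t)$, then $g(2s)\le(1+1/s)\,g(s)$.*

*Proof.* Let $O$ have period $q=g(s)$ and total deficit $D(O)\le2^{-s}\le2^{-t-1}$.

**The orbit is separated.** Suppose two distinct points of $O$ are within $2^{-t-1}/C_2$ of each other. The shorter arc between them is a periodic pseudo-orbit with one nonzero jump and length at most $q/2<g(t)$. By (A.2), it yields an orbit of period less than $g(t)$ with total deficit at most $2^{-t}$. This contradicts (1). Hence there is an integer $n\in[t,t+C]$ that is fine for $O$. Let $N$ and $\psi$ be as in Lemma A.3.

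**The optimum concentrates near it.** Let $k$ be the least integer with $2^{-k}\sqrt{\kappa q}\le s^{-3}$. Since $q\le2^{\kappa n}$, we have $k\le Cs$. Also $4^{-k}\ge s^{-6}/(4\kappa q)$. Therefore
$$
\tau(n,k)\ge c\,2^{-rt}s^{-13}/q\ \ge\ 2^{-s}/q\ \ge\ \mathrm{def}(\nu_O).
$$
The middle inequality holds for large $t$, uniformly in $s$, because $s-rt\ge(1-r/r_1)s$. By (QG) and the Cauchy–Schwarz inequality,
$$
\mu(X\setminus N)\le\int\psi\,d(\nu_O-\mu)\le\sqrt{\kappa q}\,\|\nu_O-\mu\|_n\le s^{-3}.
$$

**A better orbit.** Choose an integer $m\le Cs$ with $2C_2C_0\delta_0\lambda^m\le2^{-2s}$. The set of $y\in Y$ with $y,Ty,\dots,T^{2m}y\in N$ has measure at least $1-(2m+1)s^{-3}\ge s/(s+1)$. Split it according to the point of $O$ nearest to $y$. One part $A$ has
$$
\mu(A)\ge\frac{s}{(s+1)q}.
$$
Let $a\ge1$ be the least integer with $A\cap T^{-a}A\ne\emptyset$. The sets $A,T^{-1}A,\dots,T^{-(a-1)}A$ are disjoint, so $a\le(1+1/s)q$.

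Take $y\in A\cap T^{-a}A$. By Lemma A.3(b), the orbits of $y$ and $T^ay$ stay $\delta_0$-close for $2m$ steps. Assumption 1(i) gives $d(T^my,T^{m+a}y)\le2C_0\delta_0\lambda^m$. Apply (A.2) to the pseudo-orbit $T^my,\dots,T^{m+a-1}y$, which lies in $Y$. We obtain $g(2s)\le a$. ∎

*Completion of the proof of Theorem 1.* Suppose $g(r_1t)>r_2g(t)$ for all large $t$. Then $g(t)\ge ct^{\log r_2/\log r_1}$ for all large $t$. The exponent exceeds 1, which contradicts Lemma A.5. So there are arbitrarily large $t$ with $g(r_1t)\le r_2g(t)$.

Choose one for which Lemma A.6 applies and $r_2e^{2/(r_1t)}<2$. Put $s_j=2^jr_1t$. By induction using Lemma A.6,
$$
g(s_j)\le r_2\,g(t)\prod_{i<j}(1+1/s_i)<2g(t)\qquad\text{for all }j\ge0 .
$$
Thus $g$ is bounded. Only finitely many orbits have period below $2g(t)$, so one of them has $D(O)=0$. This contradicts the supposition that no periodic orbit is maximizing. ∎

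### A.3 Proof of Lemma 2

Fix $n,k\ge1$, and put
$$
\rho=2^{-k},\qquad a=\bar\varepsilon\,2^{-rn}n^{-2},\qquad \eta=\rho\,n^{-2}k^{-2}.
$$
Let $E_{n,k}$ be the event that two measures $\nu,\nu'\in\mathcal M$ have deficits at most $a\eta\rho/5$ for $f+\xi$ and satisfy $\|\nu-\nu'\|_n\ge\rho$. By compactness of $\mathcal M$, this is a closed condition on $f+\xi$.

Condition on all coefficients outside level $n$. Write $\zeta=(\xi_{n,z})_z$ and $\Phi(\nu)=(\int\varphi_{n,z}\,d\nu)_z$. Then
$$
\beta(f+\xi)=v(\zeta):=\max_{\nu\in\mathcal M}\big\{L(\nu)+a\langle\zeta,\Phi(\nu)\rangle\big\}
$$
for a fixed continuous functional $L$.

Let $\zeta'$ be an independent copy of $\zeta$. By convexity, $\mathbb E_{\zeta'}v(\zeta+\eta\zeta')\ge v(\zeta)$. On $E_{n,k}$, restricting the maximum to $\nu$ and $\nu'$ gives the stronger bound
$$
\mathbb E_{\zeta'}v(\zeta+\eta\zeta')\ge v(\zeta)-\frac{a\eta\rho}5+\frac{a\eta\,\|\nu-\nu'\|_n}{\sqrt{2\pi}}\ge v(\zeta)+\frac{a\eta\rho}6 .
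$$
On the other hand, $\zeta+\eta\zeta'$ has the law of $\sqrt{1+\eta^2}\,\zeta$, and each $\Phi(\nu)$ is a probability vector. Hence
$$
\mathbb E\,v(\zeta+\eta\zeta')-\mathbb E\,v(\zeta)\le a\big(\sqrt{1+\eta^2}-1\big)\,\mathbb E\max_z\zeta_z\le Ca\eta^2\sqrt n .
$$
Combining the two bounds,
$$
\Pr(E_{n,k})\le C\eta\sqrt n/\rho=Cn^{-3/2}k^{-2}.
$$
This is summable over $(n,k)$, so almost surely only finitely many of the events occur. Finally, $\tau(n,k)\le a\eta\rho/5$ whenever $n\ge5/\bar\varepsilon$. ∎

### A.4 Proofs of Lemma 3, Theorem 2 and Corollary 1

*Proof of Lemma 3.* Fix $n$ fine for $O$, and let $N$ and $\psi$ be as in Lemma A.3. Constants here depend only on the system, $O$ and $n$. Let $\nu\in\mathcal M$.

Choose $m$ with $C_0\lambda^m\le1/4$. If $y,\dots,T^{2m}y\in N$, then Lemma A.3(b) and Assumption 1(i) give
$$
d(T^my,O)\le\tfrac14\big(d(y,O)+d(T^{2m}y,O)\big).
$$
The remaining $y$ have measure at most $(2m+1)\nu(X\setminus N)$. Integrating and using invariance,
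$$
\int d(y,O)\,d\nu\le C\,\nu(X\setminus N). \tag{A.7}
$$

Given $w\in\mathrm{Lip}(X)$, solve $w-\int w\,d\nu_O=u\circ T-u$ on the finite set $O$, and extend $u$ to $X$ with $\|u\|\le C\|w\|$. The difference of the two sides is Lipschitz and vanishes on $O$. By (A.7),
$$
\Big|\int w\,d(\nu-\nu_O)\Big|\le C\|w\|\,\nu(X\setminus N).
$$

Now suppose $O$ is maximizing for some $h$, and let $t>0$. By Lemma A.3(a),
$$
\int(h+t\psi+w)\,d(\nu_O-\nu)\ge(t-C\|w\|)\,\nu(X\setminus N).
$$
By (A.7), $\nu(X\setminus N)>0$ unless $\nu=\nu_O$. So $h+t\psi$ is locked at $O$.

It follows that each line in direction $\psi$ contains at most one function for which $O$ is maximizing but which is not locked at $O$. Since $\psi$ is a sum of level-$n$ bumps, we can write $f+\xi=h+G\psi$, where $G$ is a nondegenerate normal variable independent of the random function $h$. Fubini's theorem gives the result. ∎

*Proof of Theorem 2.* By Lemma 2 and Theorem 1, almost surely some periodic orbit is maximizing for $f+\xi$. There are countably many periodic orbits, so Lemma 3 completes the proof. ∎

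*Proof of Corollary 1.* Openness holds by definition. Density follows from Theorem 2 and $\mathbb E\|\xi\|_{\mathcal B}\le C\bar\varepsilon$. The law of $\xi$ lives on a separable closed subspace of $\mathcal B$, so some compact set has positive probability. Conditioning on that set gives the measure required for prevalence.

For (b), the set of pairs $(p,\xi)$ for which $f_p+\xi$ is not locked is closed. For each fixed $p$, its section is null by Theorem 2. Apply Fubini's theorem. ∎

### A.5 Proof of Lemma 1

In Example 1, Assumption 1(i) follows from the definition of the metric. A periodic pseudo-orbit with small jumps is shadowed by the periodic sequence of its zeroth symbols, which gives (ii). In Example 2, both parts follow from the contraction of local inverse branches. In Example 3, parts (i) and (ii) are Proposition 6.4.16 and Theorem 6.4.15 (the Anosov closing lemma) of Katok and Hasselblatt (1995). Local maximality places the shadowing orbit in $X$. Assumption 1 is preserved when $d$ is replaced by $d^\alpha$ with $\alpha<1$.

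For Assumption 2, let $Z_n$ be a maximal $2^{-n-2}$-separated subset of the shift space or of $M$. Fix a smooth function $\chi\ge0$ that equals 1 on $[0,1/2]$ and 0 on $[1,\infty)$, and set
$$
\varphi_{n,z}(x)=\frac{\chi(2^{n+1}d(x,z))}{\sum_{z'\in Z_n}\chi(2^{n+1}d(x,z'))}.
$$
The denominator is at least 1. All these spaces are doubling, also under $d^\alpha$. Hence the overlap is bounded, $|Z_n|\le2^{Cn}$, and each $\varphi_{n,z}$ is $C2^n$-Lipschitz. This gives Assumption 2 with $r=1$ for the Lipschitz and Hölder classes.

For $C^\alpha(M)$ with $1\le\alpha<2$, rescale the Riemannian metric so that its injectivity radius exceeds 1. The $\varphi_{n,z}$ are then smooth, with derivatives of order $i\le2$ bounded by $C2^{in}$. Bounded overlap and interpolation give Assumption 2 with $r=\alpha$. ∎
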